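\documentclass[a4paper, 12pt, oneside, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\title[Scattering and lens rigidity for surfaces of Anosov type]{Scattering and lens rigidity for surfaces\\ of Anosov type}
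\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a compact Riemannian surface of Anosov type: its boundary is strictly convex, it has no conjugate points, and its trapped set is hyperbolic. We prove that the scattering map alone, without lengths or homotopy classes of geodesics, determines $\Sigma$ up to isometry among surfaces with strictly convex boundary and no conjugate points. If $\Sigma$ is orientable, we also prove that its unmarked lens data determine it among \emph{all} compact surfaces. This settles in dimension two the conjectures of Guedes Bonthonneau--Guillarmou--J\'ez\'equel and of Ceki\'c--Guillarmou--Lefeuvre, and strengthens the marked boundary rigidity theorem of Erchenko and Lefeuvre. The main tool is a family of fiberwise holomorphic first integrals of the geodesic flow which vanish on the trapped geodesics.
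\end{abstract}

\maketitle

\section{Introduction}

\subsection{Scattering and lens rigidity}

Let $(\Sigma,g)$ be a smooth compact connected Riemannian surface with non-empty boundary; we shall simply say a \emph{surface}. It is of \emph{Anosov type} if it has strictly convex boundary, no conjugate points and a hyperbolic trapped set (see \S\ref{ssection:geometry}). Simple disks are examples, and so are negatively curved surfaces with strictly convex boundary.

Given a unit vector $z$ at the boundary pointing strictly inward, let $\ell_g(z)\in(0,\infty]$ be the first positive time at which its geodesic meets $\partial\Sigma$. If this time is finite, we call the geodesic segment a \emph{chord} and denote its final velocity by $S_g(z)$. The map $S_g$ is the \emph{scattering map}, and $(S_g,\ell_g)$ are the \emph{lens data}. To compare two surfaces, we identify their boundaries by a given isometry, and their tangent planes along the boundary by matching the inward unit normals. The equality $S_{g_1}=S_{g_2}$ includes the equality of the domains.

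Erchenko and Lefeuvre \cite{EL} proved that two metrics of Anosov type on an oriented surface are isometric if they have the same marked boundary distance. This hypothesis amounts to three pieces of information: the scattering map, the length of each chord, and its homotopy class (the \emph{marking}). Ceki\'c, Guillarmou and Lefeuvre conjectured that the marking is not needed \cite[Conjecture 1.7]{CGL}. Guedes Bonthonneau, Guillarmou and J\'ez\'equel conjectured that the lengths are not needed either \cite[\S1]{GGJ}. We prove both conjectures for surfaces, assuming hyperbolicity for only one of the two metrics:

\begin{theorem}\label{theorem:scattering}
Let $(\Sigma_1,g_1)$ be a surface of Anosov type, and let $(\Sigma_2,g_2)$ be a surface with strictly convex boundary and no conjugate points. If $S_{g_1}=S_{g_2}$, then there is a smooth diffeomorphism $\phi\colon\Sigma_1\to\Sigma_2$, equal to the identity on the boundary, such that $g_1=\phi^*g_2$.
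\end{theorem}

The two surfaces are not assumed to be orientable or diffeomorphic. When the lengths are known, all assumptions on the second surface can be dropped:

\begin{theorem}\label{theorem:lens}
Let $(\Sigma_1,g_1)$ be an orientable surface of Anosov type, and let $(\Sigma_2,g_2)$ be any surface. If $(S_{g_1},\ell_{g_1})=(S_{g_2},\ell_{g_2})$, then there is a smooth diffeomorphism $\phi\colon\Sigma_1\to\Sigma_2$, equal to the identity on the boundary, such that $g_1=\phi^*g_2$.
\end{theorem}

Some hypothesis on $g_1$ is necessary, since there are non-isometric surfaces of revolution with the same lens data \cite{Croke,CH}. We do not know whether Theorem \ref{theorem:scattering} holds when $g_2$ is allowed to have conjugate points.

For simple disks, boundary rigidity is due to Pestov and Uhlmann \cite{PU}, and scattering rigidity among all surfaces to Wen \cite{Wen}. Guillarmou, Mazzucchelli and Tzou \cite{GMT} proved lens rigidity for non-trapping surfaces without conjugate points and with possibly non-convex boundary. A recent preprint of Alexakis and Lassas \cite{AL} treats non-trapping surfaces with convex boundary; when there is trapping, it recovers the metric up to the outermost trapped geodesics.

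For surfaces of Anosov type with trapped geodesics, the following was known without marking. Croke and Herreros \cite{CH} proved that negatively curved cylinders with convex boundary are lens rigid. Guillarmou \cite{Gui} showed that two oriented surfaces of Anosov type with the same scattering map are conformal. He left the conformal factor open, pointing out that corresponding chords were not known to be homotopic. Lens rigidity for nearby metrics was obtained in \cite{CGL}, and scattering rigidity for real-analytic metrics, in all dimensions, in \cite{GGJ}.

Theorem \ref{theorem:lens} also improves the marked result. For an arbitrary metric $g$, let $d_g(x,y,c)$ be the infimum of the lengths of the curves joining $x,y\in\partial\Sigma$ in the homotopy class $c$.

\begin{corollary}\label{corollary:marked}
Let $g_1$ be a metric of Anosov type on an oriented surface $\Sigma$, and let $g_2$ be any smooth metric on $\Sigma$. If $d_{g_1}=d_{g_2}$, then $g_1=\phi^*g_2$ for a diffeomorphism $\phi$ isotopic to the identity relative to $\partial\Sigma$.
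\end{corollary}

This is \cite[Theorem 1.1]{EL} when $g_2$ is also of Anosov type. Earlier, Guillarmou and Mazzucchelli \cite{GM} had treated negatively curved $g_1$, assuming that $g_2$ has strictly convex boundary, no conjugate points and a trapped set of measure zero.

\subsection{A transfer principle for holomorphic functions}

The proof in \cite{EL} embeds the surfaces into closed ones and applies marked length spectrum rigidity \cite{GLP}. We use neither of these results. Instead, we recover the conformal structure and the marking together from the following statement. Two chords with the same initial vector are said to \emph{correspond}.

\begin{theorem}[Transfer principle]\label{theorem:transfer}
In the setting of Theorem \ref{theorem:scattering}, suppose that $\Sigma_1$ and $\Sigma_2$ carry orientations which agree along the boundary. Let $h\in C^\infty(\Sigma_1)$ be holomorphic and nowhere zero. Then there is a nowhere zero continuous function $h^\sharp$ on $\Sigma_2$, holomorphic in the interior, with the same boundary values as $h$. Moreover, for corresponding chords $\gamma_1$ and $\gamma_2$, the variation of $\arg h$ along $\gamma_1$ equals that of $\arg h^\sharp$ along $\gamma_2$.
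\end{theorem}

The first assertion gives a conformal equivalence. The second shows that corresponding chords are homologous. The scattering maps then agree on every double cover, and iterating the argument shows that the chords are homotopic.

To prove Theorem \ref{theorem:transfer}, we extend $h$ to a fiberwise holomorphic first integral of the geodesic flow and carry it to $\Sigma_2$ through the boundary. This strategy goes back to \cite{PU}, and was adapted to hyperbolic dynamics in \cite{Gui,GLP}; finite covers also appear in \cite{GLP}. Such first integrals are the holomorphic functions on the transport twistor space, see \cite{BP,BLP,BMP}.

The difficulty is that these functions are singular along the trapped geodesics. The new ingredient, Proposition \ref{proposition:flat}, is a family of holomorphic first integrals which vanish on the trapped geodesics and converge to $1$ elsewhere. Their powers absorb the singularities, so that only the Pestov identity is needed on $\Sigma_2$. They are modeled on the outer functions of Carleson \cite{Carleson} and on the holomorphic integrating factors of Salo and Uhlmann \cite{SU}.

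Theorem \ref{theorem:lens} is reduced to Theorem \ref{theorem:scattering} in \S\ref{section:lens}, where we rule out conjugate points for $g_2$. For cylinders, this step was carried out in \cite{CH} by counting intersections.

\section{Preliminaries}

\subsection{Geometric assumptions}\label{ssection:geometry}

Let $(\Sigma,g)$ be a surface with strictly convex boundary, Gauss curvature $\kappa$ and universal cover $\wt\Sigma$. We denote by $S\Sigma$ its unit tangent bundle, endowed with the Liouville measure, by $\varphi_t$ the geodesic flow and by $X$ its generator. Let $\Gamma\subset S\Sigma$ be the set of vectors whose maximal geodesic has infinite length. The \emph{trapped set} $K\subset\Gamma$ consists of those whose geodesic is defined on all of $\R$. Both sets are compact, and $K$ lies over the interior of $\Sigma$. We put
\[
\mc U:=S\Sigma\setminus\Gamma,\qquad \mc U_\partial:=\mc U\cap\partial S\Sigma .
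\]
The set $K$ is \emph{hyperbolic} if $T(S\Sigma)|_K$ has a continuous invariant splitting $\R X\oplus E^s\oplus E^u$, where $E^s$ and $E^u$ are uniformly exponentially contracted in positive and negative time, respectively.

Any two points of $\wt\Sigma$ are joined by a minimizing geodesic. If there are no conjugate points, it is the only geodesic joining them \cite[Lemma 2.2]{GM}. For an oriented surface of Anosov type we use three results of Guillarmou \cite[\S2.1, Lemma 2.3, Proposition 2.4 and Theorem 5]{Gui}:
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} Attaching a thin collar foliated by strictly convex curves yields a surface $\Sigma_e\supset\Sigma$ of Anosov type. Geodesics leaving $\Sigma$ do not return, and reach $\partial\Sigma_e$ in bounded time.
\item\label{G2} The measure of the set of vectors which stay in $S\Sigma$ during $[0,t]$ decays exponentially in $t$.
\item\label{G3} A smooth function on $\Sigma$ with zero integral over every chord is zero.
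\end{enumerate}

Along a unit speed geodesic, $J$ denotes the solution of the Jacobi equation $J''+\kappa J=0$ with $J(0)=0$ and $J'(0)=1$. For a segment $\gamma$ of length $T$ we write $J(\gamma):=J(T)$. This number does not change when $\gamma$ is reversed. We record a classical fact.

\begin{lemma}\label{lemma:unbounded}
If the Jacobi equation has a positive solution $j$ on $[0,\infty)$, then $J$ is unbounded.
\end{lemma}

\begin{proof}
We have $J(t)=j(0)j(t)\int_0^tj^{-2}>0$ for $t>0$, and $(j/J)'=-j(0)J^{-2}$. Since $j/J>0$, this gives $\int_1^\infty J^{-2}<\infty$.
\end{proof}

\subsection{Scattering relation and Jacobi fields}

Objects attached to $(\Sigma_i,g_i)$ carry the index $i$. If both boundaries are strictly convex and $S_{g_1}=S_{g_2}$, then the two surfaces have the same set $\mc U_\partial$.

\begin{lemma}\label{lemma:jacobi}
Suppose that $\Sigma_1$ is of Anosov type, that $\partial\Sigma_2$ is strictly convex, and that $S_{g_1}=S_{g_2}$. Let $\gamma_1,\gamma_2$ be corresponding chords.
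\begin{enumerate}[label=(\roman*)]
\item One has $|J(\gamma_2)|=J(\gamma_1)>0$. The Morse index of $\gamma_2$ is even if and only if the parallel transports along $\gamma_1$ and $\gamma_2$ coincide.
\item If $\Sigma_1$ is orientable and $\gamma_2$ has no conjugate points, the Jacobi equation along $\gamma_2$ has a positive solution $j$, depending continuously on the chord, such that $j(0)=1$ and $|j'/j|\leq C$ at both endpoints. The constant $C$ is independent of the chord.
\item If $\Sigma_1$ is orientable, then $\Gamma_2\setminus K_2$ has measure zero.
\end{enumerate}
\end{lemma}

\begin{proof}
A chord making a small angle $\alpha$ with the boundary ends at distance $2\alpha/k+O(\alpha^2)$ from its starting point, where $k$ is the geodesic curvature of the boundary. Hence $k_1=k_2$, and the two Levi-Civita connections agree along the boundary.

A curve $z(s)=(x(s),v(s))$ of inward vectors defines a variation through chords. The normal part of its Jacobi field has initial data $(x'(0)^\perp,\nabla_sv(0))$, and all initial data arise in this way. Its final data are given by the same formula applied to $S_{g_i}(z(s))$. Therefore normal Jacobi fields along $\gamma_1$ and $\gamma_2$ with the same initial data have the same final data. This proves (i), because the sign of $J(\gamma_2)$ is $(-1)^{\mathrm{ind}\,\gamma_2}$.

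For (ii), extend $\gamma_1$ to a chord of the surface given by \ref{G1}. Let $j_1$ be the solution which vanishes where this longer chord starts, normalized by $j_1(0)=1$. Then $j_1'/j_1$ solves the Riccati equation on an interval exceeding that of $\gamma_1$ by a fixed amount on both sides. By the Riccati comparison theorem, it is uniformly bounded on $\gamma_1$. Let $j$ be the solution along $\gamma_2$ with the same initial data as $j_1$. The parallel transports coincide by (i), so $j$ also has the same final data. Thus $j$ is positive at both ends. It has at most one zero and its zeros are simple, so it is positive.

Finally, $\Gamma_1$ is null by \ref{G2}, so $\partial S\Sigma\setminus\mc U_\partial$ is null in $\partial S\Sigma$. The set $\Gamma_2\setminus K_2$ is its flow-out, which proves (iii).
\end{proof}

\subsection{Functional spaces}\label{ssection:functional}

Let $\Sigma$ be oriented. We refer to \cite{PSU} for the following calculus. Let $V$ generate the rotation of the fibers of $S\Sigma$, and set $H:=[V,X]$, so that $[V,H]=-X$ and $[X,H]=\kappa V$. A function on $S\Sigma$ splits into Fourier modes $u=\sum_k u_k$ with $Vu_k=iku_k$. We write
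\[
u_{\ev}:=\sum_{k\text{ even}}u_k,\qquad \PP u:=\sum_{k\geq0}u_k .
\]
One has $X=\eta_++\eta_-$, where $\eta_\pm:=(X\mp iH)/2$ shifts the modes by $\pm1$. A function $h$ on $\Sigma$ is holomorphic exactly when $\eta_-h=0$. A $1$-form $B$ is viewed as a function $B=B_1+B_{-1}$ on $S\Sigma$.

For real $w\in C^\infty(S\Sigma)$, the commutation relations give the Pestov identity
\[
X(Hw\,Vw)-H(Xw\,Vw)+V(Xw\,Hw)=\kappa(Vw)^2+(VXw)^2-(XVw)^2-(Xw)^2 .
\]
The integral of the left-hand side is $\int_{\partial S\Sigma}Vw\,(\langle v,\nu\rangle H-\langle iv,\nu\rangle X)w$, where $\nu$ is the outward normal. Both vector fields in this expression are tangent to $\partial S\Sigma$. Treating real and imaginary parts separately, we obtain for complex $w\in C^\infty(S\Sigma)$:
\begin{equation}\label{equation:pestov}
\int_{S\Sigma}\left(|XVw|^2-\kappa|Vw|^2\right)\leq\|VXw\|_{L^2}^2-\|Xw\|_{L^2}^2+C\|w\|^2_{H^1(\partial S\Sigma)} .
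\end{equation}

Each circle $S_x\Sigma$ bounds a disk in the complex line $T_x\Sigma$. We denote by $\mathscr H^p$ its Hardy spaces and by $\mathscr N^+$ its Smirnov class, and identify their elements with their boundary values. Thus $\mathscr H^2$ consists of the $L^2$ functions without negative modes, and the value of $u\in\mathscr H^2$ at the center is $u_0$. We use the following facts \cite[Chapters 1--3]{Duren}:
\begin{itemize}
\item $\mathscr N^+$ is an algebra, which contains $F$ and $e^F$ for every $F\in\mathscr H^2$;
\item a non-zero element of $\mathscr N^+$ is non-zero almost everywhere on the circle;
\item an element of $\mathscr N^+$ with bounded boundary values lies in $\mathscr H^\infty$;
\item an element of $\mathscr H^2$ extends continuously to any open arc on which its boundary values are continuous.
\end{itemize}

\section{Construction of holomorphic first integrals}\label{section:integrals}

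In this section, $(\Sigma,g)$ is oriented and of Anosov type, and $\Sigma_e$ is given by \ref{G1}. We fix $r_0\in(0,1)$, small compared to the distance from $\Sigma$ to $\partial\Sigma_e$ and to the systole of $\Sigma_e$. We also fix a smooth function $\chi\colon\R\to[0,1]$, equal to $1$ on $(-\infty,r_0]$ and to $0$ on $[2r_0,\infty)$.

\subsection{Distortion estimates}

We start with some uniform estimates along long geodesics.

\begin{lemma}\label{lemma:green}
There is $C>0$ such that, along every geodesic segment of $\Sigma_e$ of length $T\geq r_0$,
\begin{equation}\label{equation:apriori}
\|y\|_{C^1}\leq C\left(|y(0)|+|y(T)|+\|y''+\kappa y\|_{C^0}\right),\qquad y\in C^2([0,T]).
\end{equation}
Moreover, the Dirichlet Green function $G$ of $-\partial_t^2-\kappa$ on $[0,T]$ satisfies $|G|\leq C$.
\end{lemma}

\begin{proof}
By interpolation, it is enough to bound $\|y\|_{C^0}$. If this fails, there are segments and functions $y_n$ with $\|y_n\|_{C^0}=1$ for which the right-hand side tends to $0$. The $y_n$ are bounded in $C^2$. Move the origin of time to a maximum of $|y_n|$ and pass to a limit. We obtain a geodesic defined on a closed interval $I$, and a bounded solution $y\not\equiv0$ of the Jacobi equation which vanishes at the finite endpoints of $I$.

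The interval $I$ is not compact, since there are no conjugate points. It is not $\R$, since a hyperbolic orbit carries no non-zero bounded normal Jacobi field. If $I$ is a half-line, then \ref{G1} applied to $\Sigma_e$ shows that the geodesic extends slightly past its endpoint without conjugate points. This gives a positive solution on $I$, contradicting Lemma \ref{lemma:unbounded}.

By duality, \eqref{equation:apriori} gives $\|G(s,\cdot)\|_{L^1}\leq C$. So the measure $\partial_t^2G(s,\cdot)=-\kappa G(s,\cdot)-\delta_s$ has bounded mass. As $\partial_tG(s,\cdot)$ has mean zero, it is bounded. We conclude using $\|G(s,\cdot)\|_{L^\infty}^2\leq2\|G(s,\cdot)\|_{L^1}\|\partial_tG(s,\cdot)\|_{L^\infty}$.
\end{proof}

If the potential $\kappa$ on $[0,T]$ depends on a parameter $p$, variation of constants gives
\begin{equation}\label{equation:variation}
\begin{split}
\partial_p\log J(T)&=-\int_0^TG(t,t)\,\partial_p\kappa(t)\,\dd t,\\
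\partial_pG(s,t)&=\int_0^TG(s,r)\,\partial_p\kappa(r)\,G(r,t)\,\dd r .
\end{split}
\end{equation}
A geodesic segment of $\Sigma_e$ depends smoothly on its endpoints, which we read in a fixed finite atlas.

\begin{lemma}\label{lemma:polynomial}
Let $B$ range in a bounded set of smooth $1$-forms on $\Sigma_e$, and let $\gamma$ be a segment of length $T\geq r_0$. Consider its length, its initial and final velocities, $\int_\gamma B$ and $\log J(\gamma)$ as functions of its endpoints. Their derivatives of order $k\geq1$ are bounded by $C_k(1+T)^{m_k}$, where $C_k$ and $m_k$ do not depend on $\gamma$.
\end{lemma}

\begin{proof}
Let $c(t,p)$, $t\in[0,T]$, be the nearby constant speed geodesic with pair of endpoints $p$. Let $Y_\alpha$ be an iterated covariant derivative of $c$ in $p$, of order $|\alpha|\geq1$. Differentiating the geodesic equation gives
\[
\nabla_t^2Y_\alpha+\mathrm{Rm}(Y_\alpha,\dot c)\dot c=Q_\alpha .
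\]
Here $Q_\alpha$ is a universal polynomial in $\dot c$, the curvature tensor and its derivatives, and the fields $Y_\beta,\nabla_tY_\beta$ with $|\beta|<|\alpha|$. The values of $Y_\alpha$ at $t=0$ and $t=T$ are bounded. Along $\gamma$, the normal component of $Y_\alpha$ is controlled by \eqref{equation:apriori}. The tangential component solves an equation $y''=q$, which costs a factor $C(1+T)^2$. By induction, $Y_\alpha$ and $\nabla_tY_\alpha$ are polynomially bounded in $T$.

This handles all the quantities except $\log J$. For the latter, note that the value of $J$ for $c(\cdot,p)$ is $|\dot c|$ times the value $J(T)$ computed with the potential $\kappa(c)|\dot c|^2$. It remains to iterate \eqref{equation:variation} and to use $|G|\leq C$.
\end{proof}

The next lemma is only needed in \S\ref{section:lens}. We parametrize the inward directions at a boundary point by an angle $\theta\in(0,\pi)$.

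\begin{lemma}\label{lemma:two-sided}
\begin{enumerate}[label=(\roman*)]
\item There is $c>0$ such that $J(1)\geq c$ and $J(t)\geq ce^{c(t-s)}J(s)$ for $1\leq s\leq t$, along every geodesic of $\Sigma$ defined on $[0,t]$.
\item Let $x\in\partial\Sigma$, and let $\theta_*$ be a direction at $x$ with $\ell_g(\theta_*)=\infty$. There is $C>0$ with the following property. If $\ell_g(\theta)<\infty$, then on \emph{each} side of $\theta_*$ there is a direction $\theta'$ such that $|\theta'-\theta_*|\leq|\theta-\theta_*|$ and $\ell_g(\theta')\leq\ell_g(\theta)+C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first bound follows from compactness. Let $t\geq1$, and solve $y''+\kappa y=1$ with $y(0)=y(t)=0$. Then $\Phi(t):=\int_0^tJ=J(t)y'(t)\leq CJ(t)$ by \eqref{equation:apriori}. Conversely $J(t)\leq C\int_{t-1}^tJ\leq C\Phi(t)$, because $J$ is a non-negative solution of a linear equation with bounded coefficients. Since $\Phi'=J$, the claim follows from Gronwall's lemma.

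(ii) In polar coordinates at a lift of $x$, the metric of $\wt\Sigma$ is $\dd t^2+J(t,\theta)^2\dd\theta^2$. As $|\partial_\theta\kappa|\leq CJ$, formula \eqref{equation:variation} gives $|\partial_\theta\log J|\leq C\Phi\leq CJ$ for $t\geq1$. In other words,
\begin{equation}\label{equation:lipschitz}
|\partial_\theta(1/J)|\leq C\qquad(t\geq1).
\end{equation}
Let $T:=\ell_g(\theta)+1$ and $\delta:=c_0/J(T,\theta_*)$, where $c_0>0$ is small and independent of $\theta$. Suppose that all directions $\theta'$ with $|\theta'-\theta_*|\leq\delta$ survive up to some time $t\in[1,T]$; this is true for $t=1$. By \eqref{equation:lipschitz} and (i), they satisfy
\[
1/2\leq J(t,\theta')/J(t,\theta_*)\leq2 .
\]
At time $t$, these geodesics are therefore within distance $2\delta J(t,\theta_*)\leq Cc_0$ of the geodesic of $\theta_*$. The latter stays at a fixed positive distance from the boundary for $t\geq1$. By continuity, if $c_0$ is small, all these directions survive up to time $T$. In particular $|\theta-\theta_*|>\delta$.

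Let $I$ be one of the two intervals of length $\delta$ with endpoint $\theta_*$, and let $D:=\max_\Sigma d(\cdot,\partial\Sigma)$. Suppose that $\ell_g>T+T'+2D$ on $I$, for some $T'\geq0$. Then the polar rectangle $[T+T',T+T'+2D]\times I$ contains no boundary point, and $J\geq\frac12cc_0e^{cT'}/\delta$ on it. A path of length at most $D$ from its center to the boundary must leave it through a lateral side. Hence $D\geq\frac14cc_0e^{cT'}$, which bounds $T'$.
\end{proof}

\subsection{Prescription of the zeroth Fourier mode}

Let $\tau(z)$ be the exit time from $\Sigma_e$. For a real $1$-form $B$ on $\Sigma_e$ and $a\in C^\infty(S\Sigma_e)$, set
\[
R_Ba(z):=\int_0^{\tau(z)}e^{i\int_0^tB(\varphi_sz)\dd s}\,a(\varphi_tz)\,\dd t,\qquad L(z):=\tau(z)+\tau(-z).
\]
These functions are smooth on $\mc U$, where $(X+iB)R_Ba=-a$ and $XL=0$. Note that $L=2(R_01)_{\ev}$ and that $L\to\infty$ at $\Gamma$. In what follows, constants are uniform when $B$ stays in a bounded set of smooth forms.

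Geodesics which meet $\Sigma$ cross $\partial\Sigma_e$ with uniform transversality. Gronwall's lemma therefore gives, on $\mc U$ and for $k\geq1$,
\begin{equation}\label{equation:gronwall}
|R_Ba|\leq\|a\|_{C^0}L,\qquad|\nabla^kR_Ba|\leq C_k\|a\|_{C^k}e^{C_kL},\qquad|\dd L|\leq C_0e^{C_0L}.
\end{equation}
The constant $C_0>0$ is fixed from now on.

For $B=0$, the operator $\psi\mapsto(R_B\psi)_0$ was analyzed microlocally in \cite[\S5]{Gui}. We need a twisted version, and give a direct proof.

\begin{lemma}\label{lemma:modes}
\begin{enumerate}[label=(\roman*)]
\item For all $p\geq1$, $\sup_{x\in\Sigma}\int_{S_x\Sigma}L^p<\infty$. In particular, $\Gamma$ meets every fiber in a null set.
\item For $b\in C^\infty(S\Sigma)$, the function $(b\,R_Ba)_0$ is smooth on $\Sigma$, and its $C^k$-norm is at most $C_k\|a\|_{C^{k+5}}\|b\|_{C^{k+5}}$.
\item Let $A$ be a real $1$-form on $\Sigma_e$. There are $t_0,C>0$ such that, for $|t|<t_0$ and $f\in C^\infty(\Sigma)$, one can find $\psi\in C^\infty(\Sigma_e)$ with $(R_{tA}\psi)_0=f$ on $\Sigma$ and $\|\psi\|_{C^1}\leq C\|f\|_{C^4}$.
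\end{enumerate}
\end{lemma}

\begin{proof}
Extend $b$ to $S\Sigma_e$, and split the integral defining $R_Ba$ with the weights $\chi(t)$ and $1-\chi(t)$. The first part clearly satisfies (ii). In the second, make the change of variables $y=\exp_x(tv)$. Its contribution to $(bR_Ba)_0(x)$ becomes $\int_{\Sigma_e}\mc K(x,y)\,\dd y$, where
\[
\mc K(x,y):=\frac1{2\pi}\sum_{\gamma}(1-\chi(T_\gamma))\,b(\dot\gamma(0))\,a(\dot\gamma(T_\gamma))\,\frac{e^{i\int_\gamma B}}{J(\gamma)} .
\]
The sum runs over the geodesic segments from $x$ to $y$, and $T_\gamma$ is the length of $\gamma$.

Each term is locally smooth in $(x,y)$. By Lemma \ref{lemma:polynomial}, its derivatives of order at most $k+5$ are bounded by $C\|a\|_{C^{k+5}}\|b\|_{C^{k+5}}(1+T_\gamma)^m/J(\gamma)$, for some $m=m(k)$. Undoing the change of variables and applying \ref{G2} to $\Sigma_e$, we find
\[
\iint\sum_\gamma\frac{(1+T_\gamma)^m}{J(\gamma)}\,\dd x\,\dd y\leq\int_{S\Sigma_e}(1+\tau)^{m+1}<\infty .
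\]
So the series converges absolutely in $W^{k+5,1}$ on each chart of $\Sigma_e\times\Sigma_e$, and hence in $C^k$. This proves (ii). By dominated convergence, $\mc K\in C^\infty$ depends continuously on $B$. The same argument with $a=b=1$, $B=0$ and an additional weight $t^{p-1}$ proves (i).

For (iii), embed $\Sigma_e$ in a closed Riemannian surface $M$, with Laplacian $\Delta\geq0$. Choose a real function $\rho\in C_c^\infty(\Sigma_e^\circ)$ equal to $1$ on $\Sigma$, and set
\[
N_t\psi:=\rho\,(R_{tA}(\rho\psi))_0+(1-\rho)(1+\Delta)^{-1/2}((1-\rho)\psi).
\]
The kernel of the first term is $\rho(x)\rho(y)$ times the sum of a smooth kernel $\mc K$ and of $\chi(T_\gamma)e^{it\int_\gamma A}/(2\pi J(\gamma))$, where $\gamma$ is the short segment from $x$ to $y$. The function $J(\gamma)/T_\gamma$ is smooth and equals $1$ on the diagonal. Hence $N_t$ is an elliptic pseudodifferential operator on $M$, with principal symbol $(\rho^2+(1-\rho)^2)|\xi|^{-1}$. As a map $H^3(M)\to H^4(M)$, it depends continuously on $t$ in norm.

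The operator $N_0$ is real and symmetric, so its index is zero. If $\psi$ is real and $N_0\psi=0$, then $\psi$ is smooth, and Santal\'o's formula gives
\[
0=\langle N_0\psi,\psi\rangle=\frac1{4\pi}\int_{\text{chords of }\Sigma_e}\Big(\int_\gamma\rho\psi\Big)^2\dd\gamma+\|(1+\Delta)^{-1/4}((1-\rho)\psi)\|^2_{L^2}.
\]
Thus $(1-\rho)\psi=0$, and $\rho\psi=0$ by \ref{G3}. So $N_0$ is invertible, and so is $N_t$ for small $t$, with uniformly bounded inverse. Extend $f$ smoothly to $M$ with control of the $H^4$-norm, and take $\psi:=\rho N_t^{-1}f$. This function is smooth by ellipticity, and the estimate follows from $H^3(M)\subset C^1(M)$.
\end{proof}

\begin{lemma}\label{lemma:szego}
Let $Y=(R_Ba)_{\ev}$. Then $\PP Y$ lies in $\mathscr H^2$ on every fiber and is smooth on $\mc U$. For every $\eps>0$,
\[
|\PP Y|\leq C_\eps\|a\|_{C^1}e^{\eps L},\qquad|\dd(\PP Y)|\leq C_ae^{CL}.
\]
If $c$ is a constant and $Y':=c+Y$ satisfies $(X+iB)Y'=0$ on $\mc U$, then
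\begin{equation}\label{equation:projection}
(X+iB)\PP Y'=(\eta_-+iB_{-1})Y_0' .
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{lemma:modes}(i). Let $\theta$ be a global angular coordinate on $S\Sigma$, and fix $z=(x,\theta)\in\mc U$. By \eqref{equation:gronwall}, the function $e^{-C_0L}$, extended by zero, is Lipschitz on $S\Sigma$. So we can choose $\delta=C^{-1}e^{-CL(z)}$ in such a way that $L\leq L(z)+1$ and $\delta|\dd Y|\leq\|a\|_{C^1}$ on the ball of radius $\delta$ about $z$. We have
\[
\PP Y(z)=Y(z)+\frac1{2\pi}\int_0^{2\pi}\frac{Y(x,\theta')-Y(x,\theta)}{1-e^{i(\theta-\theta')}}\,\dd\theta' .
\]
The region $|\theta'-\theta|<\delta$ contributes $O(\|a\|_{C^1})$. By H\"older's inequality and Lemma \ref{lemma:modes}(i), the rest contributes at most $C_p\|a\|_{C^0}(1+L(z))\delta^{-1/p}$. Taking $p$ large gives the first bound.

Next, let $\zeta$ be a cutoff supported in this ball and equal to $1$ on the ball of half the radius, with $|\nabla^k\zeta|\leq C_k\delta^{-k}$. The function $\PP(\zeta Y)$ is smooth, and its $C^1$-norm is at most $C\|\zeta Y\|_{C^2}\leq C_ae^{CL(z)}$. Near $z$,
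\[
\PP((1-\zeta)Y)(x,\theta)=(b_\theta Y)_0(x),\qquad b_\theta(x,\theta'):=\frac{1-\zeta(x,\theta')}{1-e^{i(\theta-\theta')}} .
\]
After multiplication by a cutoff in $(x,\theta)$ supported in the ball of radius $\delta/4$, the function $b_\theta$ is smooth in all its variables, with derivatives bounded by powers of $1/\delta$. Lemma \ref{lemma:modes}(ii) then gives the smoothness and the second bound.

Finally, $\chi(L-n)Y'$ is a smooth solution of the transport equation on $S\Sigma$, and converges to $Y'$ in $L^1$ as $n\to\infty$. So the equation holds in distributions, which means that
\[
(\eta_++iB_1)Y'_{k-1}+(\eta_-+iB_{-1})Y'_{k+1}=0\qquad(k\in\Z).
\]
Since $Y'$ is even, summing these relations gives \eqref{equation:projection}.
\end{proof}

\subsection{First integrals vanishing on the trapped geodesics}

Only the boundary values of first integrals will be transferred.

\begin{definition}
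Let $\mc A$ be the algebra of even functions $u\in C^\infty(\mc U_\partial)$ such that:
\begin{enumerate}[label=(\roman*)]
\item $u\circ S_g=u$ on the domain of $S_g$;
\item $u$ lies in $\mathscr N^+$ on every fiber over $\partial\Sigma$;
\item $|u|+|\dd u|\leq Ce^{CL}$ for some $C>0$.
\end{enumerate}
We say that $u\in\mc A$ is \emph{flat} if $|u|+|\dd u|\leq Ce^{-(C_0+1)L}$ for some $C>0$.
\end{definition}

\begin{lemma}\label{lemma:extension}
Let $h\in C^\infty(\Sigma)$ be holomorphic and nowhere zero. There is $U\in C^\infty(\mc U)$, lying in $\mathscr H^2$ on every fiber, such that $U_0=0$, $X(he^U)=0$, and the restrictions of $he^U$ and $(he^U)^{-1}$ to $\mc U_\partial$ belong to $\mc A$.
\end{lemma}

\begin{proof}
Let $f:=\log|h|$. Lemma \ref{lemma:modes}(iii) provides a real function $\psi$ with $(R_0\psi)_0=f$. Since $XR_0\psi=-\psi$ is even and $X$ reverses parity, $w:=(R_0\psi)_{\ev}$ satisfies $Xw=0$. Put $U:=2(\PP w-f)$. By \eqref{equation:projection},
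\[
XU=2\eta_-f-2Xf=-2\eta_+f=-Xh/h .
\]
Moreover $\re U=w-f=O(L)$. The required bounds now follow from Lemma \ref{lemma:szego}.
\end{proof}

\begin{proposition}\label{proposition:flat}
For all small $t>0$ there is $u_t\in\mc A$, equal to $1$ at the center of each fiber, such that
\[
|u_t|\leq C_te^{-tL/2},\qquad|u_t-1|\leq Cte^{L},
\]
where $C$ is independent of $t$. Consequently, for every $a\in\mc A$, the function $au_t^k$ is flat for all sufficiently large $k$.
\end{proposition}

\begin{proof}
Let $W:=2\PP L-L_0$, so that $\re W=L>0$. Let $A$ be a real $1$-form on $\Sigma_e$ which equals $-HL_0$ on $\Sigma$. Then $iA=\eta_+L_0-\eta_-L_0$, and \eqref{equation:projection} gives $XW=-iA$. The function $e^{-tW}$ has the desired decay, but it satisfies $Xe^{-tW}=itAe^{-tW}$. We correct it by a solution of the oppositely twisted equation. Since $A$ is real, this correction grows more slowly than any exponential of $L$.

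By Lemma \ref{lemma:modes}(ii), the function $f_t:=e^{tL_0}-1-it(R_{tA}A)_0$ is smooth and is $O(t)$ in $C^4(\Sigma)$. By Lemma \ref{lemma:modes}(iii), there is $\psi_t$ with $(R_{tA}\psi_t)_0=f_t$ and $\|\psi_t\|_{C^1}=O(t)$. Define
\[
Y:=1+\big(R_{tA}(itA+\psi_t)\big)_{\ev},\qquad\text{so that } Y_0=e^{tL_0}.
\]
The operator $X+itA$ reverses parity, and it maps $1+R_{tA}(itA+\psi_t)$ to the even function $-\psi_t$. Hence $(X+itA)Y=0$. As $iA_{-1}=-\eta_-L_0$, formula \eqref{equation:projection} yields
\[
(X+itA)\PP Y=(\eta_-+itA_{-1})e^{tL_0}=0 .
\]
Therefore $u_t:=e^{-tW}\PP Y$ is an even first integral on $\mc U$. It lies in $\mathscr H^2$ on each fiber, and equals $1$ at the center.

By Lemma \ref{lemma:szego}, $|\dd u_t|\leq Ce^{CL}$ and $|u_t|=e^{-tL}|\PP Y|\leq C_te^{-tL/2}$. The same lemma gives $|\PP Y-1|\leq Cte^L$ and $|W|\leq Ce^L$. Since $\re W>0$, we obtain $|u_t-1|\leq|\PP Y-1|+t|W|\leq Cte^L$. The last assertion follows from the Leibniz rule.
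\end{proof}

\section{Lens data and conjugate points}\label{section:lens}

The goal of this section is the following statement.

\begin{proposition}\label{proposition:lens}
Under the assumptions of Theorem \ref{theorem:lens}, the surface $(\Sigma_2,g_2)$ has strictly convex boundary and no conjugate points.
\end{proposition}

Convexity is read from the short chords. Let $k_i$ be the geodesic curvature of $\partial\Sigma_i$ at a given point. A $g_2$-geodesic leaving this point at a small angle $\alpha$ is, at time $t$, at distance
\[
t\sin\alpha-\tfrac12k_2t^2\cos^2\alpha+O(t^3)
\]
from the boundary. This quantity vanishes at the common exit time $2\alpha/k_1+O(\alpha^2)$. Hence $k_2=k_1>0$.

\subsection{Geodesics issued from the boundary}

\begin{lemma}\label{lemma:chords}
The surface $\Sigma_2$ is orientable. Two distinct points of $\partial\wt\Sigma_2$ are joined by exactly one geodesic, and it has no conjugate points.
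\end{lemma}

\begin{proof}
An orientation of $\Sigma_1$ orients $T\Sigma_2$ along the boundary. By Lemma \ref{lemma:jacobi}(i), a chord of $\Sigma_2$ has even index if and only if its parallel transport respects this orientation. This condition depends only on the homotopy class of the chord, and the shortest chord of a class has index $0$. So all chords have even index, and $\Sigma_2$ is orientable.

Attach to $\Sigma_2$ infinite collars foliated by strictly convex curves, so as to obtain a complete surface. Geodesics between points of $\Sigma_2$ do not enter the collars. Two distinct points of $\partial\wt\Sigma_2$ are not conjugate along any geodesic, by Lemma \ref{lemma:jacobi}(i). By \cite[Theorem 17.3]{Milnor}, the space of paths joining them has the homotopy type of a CW complex with one cell for each geodesic, of dimension equal to its index. This space is contractible and all the cells are even-dimensional. So there is a single cell, of dimension $0$.
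\end{proof}

Let $x\in\partial\wt\Sigma_2$. The directions of chords are dense among the inward directions at $x$, by Lemma \ref{lemma:modes}(i). Hence every geodesic issued from $x$ is minimizing. With Lemma \ref{lemma:chords}, this shows that polar coordinates at $x$ are global coordinates on $\wt\Sigma_2\setminus\{x\}$. Denote by $\theta_x\in(0,\pi)$ the positively oriented angular coordinate. The kernel of $\dd\theta_x$ is radial, so:
\begin{enumerate}[label=(M)]
\item\label{M} If a geodesic is not part of a geodesic issued from $x$, the derivative of $\theta_x$ along it never vanishes. In particular, it meets each geodesic issued from $x$ at most once, and transversally.
\end{enumerate}

We call \emph{line} a geodesic $\gamma\colon\R\to\wt\Sigma_2$. Lines are injective by \ref{M}. They are also proper. Indeed, $\theta_x\circ\gamma$ is monotone and bounded, so a limit of vectors $\dot\gamma(t_n)$ with $|t_n|\to\infty$ would generate a line on which $\theta_x$ is constant.

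A line therefore has two sides. The segment from $x$ to $\gamma(0)$ meets $\gamma$ only at its endpoint, so the side containing $x$ is determined by the sign of $\dd\theta_x(\dot\gamma(0))$. Both sides contain boundary points, since the open interval $\theta_x(\gamma)$ contains the direction of a chord.

\subsection{The trapped set has empty interior}

\begin{lemma}\label{lemma:interior}
The set $K_2$ has empty interior.
\end{lemma}

\begin{proof}
Suppose that there is a small open ball $O\subset S\wt\Sigma_2$ of vectors tangent to lines. Each $\dd\theta_x$ has constant sign on $O$. So all these lines induce the same partition $\partial\wt\Sigma_2=\mc L\sqcup\mc R$ into points on their left and points on their right. By Poincar\'e recurrence and properness, one of them passes through $sO$ for a deck transformation $s\neq1$. As $s$ preserves the orientation, it preserves $\mc L$ and $\mc R$.

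Let $\mc P$ be the set of all lines separating $\mc L$ from $\mc R$, oriented so that $\mc L$ is on the left. This set is $s$-invariant and infinite. We shall reach a contradiction by showing that it has only one element. The first step follows Morse's construction of extremal geodesics \cite{Morse}.

Fix $x\in\mc L$. Let $c_{m,n}$ be the chord from $s^mx$ to $s^nx$, and put $c_n:=c_{0,n}$.

\begin{claim}\label{claim:left}
There is an $s$-invariant line $\sigma\in\mc P$ which lies in the closed left side of every $\gamma\in\mc P$. Given any $s$-invariant neighborhood of the orbit $\dot\sigma$, the vectors $\dot c_n$ lie in it, except on initial and final segments whose lengths are bounded independently of $n\geq1$.
\end{claim}

\begin{proof}
Fix a chord $c$ from $x$ to $\mc R$. The vectors based on $c$ and tangent to a line of $\mc P$ form a compact set. The time at which such a line crosses $sc$ is continuous on this set, hence bounded. So a given $\gamma\in\mc P$ crosses the chords $s^nc$ at times $t_n$ with bounded increments. Also $|t_n-t_m|\geq d(s^nc,s^mc)$, which tends to infinity with $|n-m|$. It follows that $t_n$ tends to opposite infinities as $n\to\pm\infty$.

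Let $c'$ be any chord from $\mc L$ to $\mc R$. It is crossed once by $\gamma$, and it is disjoint from $s^nc$ when $|n|$ is large. Hence it separates $s^{-m}x$ from $s^nx$ for large $m,n$, and $c_{-m,n}$ crosses it. Parametrize $c_{-m,n}$ from its crossing with $c$. Its crossing time with $c'$ is bounded, since chords are minimizing. Thus every limit $\sigma$ of these chords, as $m,n\to\infty$, is a line which meets all the chords $c'$. So $\sigma\in\mc P$.

By \ref{M}, the chords $c_{-m,n}$ stay on the left of every $\gamma\in\mc P$, so $\sigma$ lies in the closed left side of $\gamma$. At most one line of $\mc P$ has this property. Hence $\sigma$ is $s$-invariant, and $c_{-m,n}\to\sigma$.

Translating by powers of $s$, we see that $\dot c_n$ stays in the given neighborhood between its crossings with $s^kc$ and $s^{n-k}c$, for some $k$ independent of $n$. The two remaining segments are minimizing, so their lengths are bounded.
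\end{proof}

Modulo $s$, the line $\sigma$ is a closed geodesic, and it is hyperbolic. Otherwise, for every $\eps>0$ there would be $T>0$ such that $\|\dd\varphi_T\|\leq e^{\eps T}$ near $\dot\sigma$. Claim \ref{claim:left} would then give $J(c_n)\leq C_\eps e^{\eps\ell(c_n)}$. On the other hand, the corresponding chord of $\Sigma_1$ has the same length and the same value of $J$. By Lemma \ref{lemma:two-sided}(i), $J(c_n)$ therefore grows exponentially with $\ell(c_n)$.

We now use the lengths to compare the two sides of $\sigma$.

\begin{claim}\label{claim:right}
There is a geodesic $\beta$, issued from a point $y\in\mc R$, which is asymptotic to $\sigma$ and disjoint from it.
\end{claim}

\begin{proof}
We work modulo $s^2$, so that the multipliers of $\sigma$ are positive. Take a small transversal to the flow at a point of $\dot\sigma$ where the unstable Jacobi field is non-zero. A smooth surface diffeomorphism is $C^1$-linearizable near a hyperbolic fixed point \cite{Hartman}. So there are $C^1$ coordinates $(a,b)$ in which the return map is $(a,b)\mapsto(\Lambda a,b/\Lambda)$ on the box $|a|,|b|\leq1$, with $\Lambda>1$. We can arrange that the vectors $(a,0)$ with $0<a\leq\Lambda$ are based strictly on the right of $\sigma$. The return time is $\ell(\sigma)+O(|a|+|b|)$, where $\ell(\sigma)$ is the period.

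Along a subsequence, the initial directions $\theta_n$ of the chords $c_n$ converge to some $\theta_*$. By Claim \ref{claim:left}, the orbit of $\theta_*$ converges to $\dot\sigma$, so it hits the interior of the box at a point where $a=0$. Nearby directions $\theta$ hit the box at points $(a(\theta),b(\theta))$ which are $C^1$ in $\theta$.

We have $a'(\theta_*)\neq0$. If not, the field $J$ along the geodesic of $\theta_*$ would be stable, hence bounded. But a limit of the solutions given by Lemma \ref{lemma:jacobi}(ii) along the $c_n$ is non-negative with $j(0)=1$, hence positive. This contradicts Lemma \ref{lemma:unbounded}.

Consequently, for $\theta\neq\theta_*$ close to $\theta_*$, the iterates of $(a(\theta),b(\theta))$ reach $1<|a|\leq\Lambda$ at a time
\[
T(\theta)=\frac{\ell(\sigma)}{\log\Lambda}\,\log\frac1{|\theta-\theta_*|}+O(1).
\]
Claim \ref{claim:left} gives $\ell_{g_2}(\theta_n)\leq T(\theta_n)+C$. Since $\ell_{g_2}=\ell_{g_1}$, Lemma \ref{lemma:two-sided}(ii) provides directions $\theta_n'$ such that
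\[
a(\theta_n')>0,\qquad|\theta_n'-\theta_*|\leq|\theta_n-\theta_*|,\qquad\ell_{g_2}(\theta_n')\leq\ell_{g_2}(\theta_n)+C\leq T(\theta_n')+C' .
\]
These chords pass through points $(a_n,b_n)$ with $1<a_n\leq\Lambda$ and $b_n\to0$, and they exit a bounded time later. For large $n$ they have crossed $\sigma$, so they end in $\mc R$ by \ref{M}.

In the limit we find a vector $(a,0)$, with $1\leq a\leq\Lambda$, whose geodesic exits at a point $y\in\mc R$. Let $\beta$ be this geodesic, reversed and lifted to $\wt\Sigma_2$. It is asymptotic to $\sigma$, and it passes through the base points of all the vectors $(\Lambda^{-k}a,0)$. These points lie on the right of $\sigma$, as does $y$. By \ref{M}, $\beta$ does not meet $\sigma$.
\end{proof}

Let $\gamma\in\mc P$. The directions of chords contained in the open interval $\theta_y(\gamma)$ are exactly those of the chords from $y$ to $\mc L$. By density, this interval does not depend on $\gamma$. Since $\beta$ misses $\sigma$, it misses every $\gamma\in\mc P$, and so lies on its right. The same holds for the translates $s^k\beta$, which accumulate on all of $\sigma$. So $\sigma$ lies in the closed right side of $\gamma$. It also lies in the closed left side, hence $\gamma=\sigma$. This is the desired contradiction.
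\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:lens}]
Strict convexity was shown above. By Lemmas \ref{lemma:interior} and \ref{lemma:jacobi}(iii), the set $\Gamma_2$ has empty interior. Chords have no conjugate points, by Lemma \ref{lemma:chords}. If an infinite geodesic carried a pair of conjugate points, we could slide the pair slightly so that both points lie in the interior. Zeros of Jacobi fields are simple, so nearby chords would also have conjugate points. This is impossible.
\end{proof}

\section{Proof of main results}

\subsection{Proof of the transfer principle}

We work under the assumptions of Theorem \ref{theorem:transfer}. The function $L$ and the algebra $\mc A$ are those of $\Sigma_1$, whereas $X,H,V$ and $\kappa$ now refer to $\Sigma_2$. Let $D\Sigma_2$ be the closed unit disk bundle. We call a function on an open subset of $D\Sigma_2$ \emph{fiberwise holomorphic} if it is continuous, and holomorphic in the interior of each fiber.

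Since $S_{g_1}=S_{g_2}$, every $u\in\mc A$ extends uniquely to an even first integral $u^\sharp$ on $\mc U_2$. The map $u\mapsto u^\sharp$ is a homomorphism of algebras.

\begin{lemma}\label{lemma:flat}
If $u\in\mc A$ is flat, then $u^\sharp$ extends to a fiberwise holomorphic function on $D\Sigma_2$ which vanishes on $\Gamma_2$. Its restriction to the zero section is holomorphic in the interior of $\Sigma_2$.
\end{lemma}

\begin{proof}
\textbf{Step 1: approximation.} The functions $f^n:=\chi(L-n)u$ are smooth, even, invariant under the scattering map, and compactly supported in $\mc U_\partial$. By flatness and \eqref{equation:gronwall}, they converge in $C^1(\partial S\Sigma_2)$ to $u$, extended by zero. Let $F^n$ be the invariant extension of $f^n$ to $S\Sigma_2$, set to zero on $\Gamma_2$.

The function $F^n$ is compactly supported in $\mc U_2$, and we claim that it is smooth. This only needs checking near a vector tangent to the boundary, where we use the fold argument of \cite{PU}. By strict convexity and the Morse lemma with parameters, there are local coordinates $(t,y_1,y_2)$ in which the orbits are the lines $y=\mathrm{const}$ and $S\Sigma_2=\{y_1\geq t^2\}$. On the boundary, $f^n$ is a smooth function of $(t,y_2)$ which is even in $t$. By Whitney's theorem \cite{Whitney}, it is a smooth function of $(t^2,y_2)=(y_1,y_2)$. This proves the claim.

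The $F^n$ converge uniformly to the extension $F$ of $u^\sharp$ by zero, which is therefore continuous. Put
\[
w^n:=(1-\PP)F^n,\qquad w:=(1-\PP)F,\qquad\psi^n:=Vw^n .
\]
Then $w^n\to w$ in $L^2(S\Sigma_2)$, and we must show that $w=0$. On the fibers over the boundary, $u$ is bounded and lies in $\mathscr N^+$, so it has no negative modes. Hence
\[
\eps_n:=\|w^n\|^2_{H^1(\partial S\Sigma_2)}\longrightarrow0 .
\]

\textbf{Step 2: the energy estimate.} Since $F^n$ is even and invariant, $Xw^n=\eta_+F^n_{-2}$ has only the mode $-1$. So $VXw^n=-iXw^n$, and \eqref{equation:pestov} becomes
\begin{equation}\label{equation:energy}
\int_{S\Sigma_2}\left(|X\psi^n|^2-\kappa|\psi^n|^2\right)\leq C\eps_n .
\end{equation}
By Lemma \ref{lemma:jacobi}(iii), this integral is the sum of the integrals over $K_2$ and over $\mc U_2$.

The integral over $K_2$ is non-negative. To see this, let $\zeta\in C_c^\infty(\R)$ be real with $\int\zeta^2=1$. As $g_2$ has no conjugate points, the index form of $t\mapsto\zeta(t)\psi^n(\varphi_tz)$ is non-negative for each $z\in K_2$. Integrating in $z$, and using the invariance of the measure and $\int\zeta\zeta'=0$, we get
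\[
\int_{K_2}\left(|X\psi^n|^2-\kappa|\psi^n|^2\right)+\|\zeta'\|_{L^2}^2\int_{K_2}|\psi^n|^2\geq0 .
\]
The norm $\|\zeta'\|_{L^2}$ can be taken arbitrarily small.

On the chords, set $r:=j'/j$ with $j$ as in Lemma \ref{lemma:jacobi}(ii). The Riccati equation gives
\[
|X\psi^n|^2-\kappa|\psi^n|^2=|X\psi^n-r\psi^n|^2+X(r|\psi^n|^2).
\]
Since $r$ is uniformly bounded at the endpoints of the chords, Santal\'o's formula and \eqref{equation:energy} yield
\[
\int_{\mc U_2}|X\psi^n-r\psi^n|^2\leq C\eps_n .
\]

\textbf{Step 3: unique continuation.} Fix a chord, and let $\mc T\subset\mc U_2$ be a thin tube of orbits around it. On $\mc T$, the lengths of the orbits and the function $r$ are bounded. Also $\psi^n\to0$ in $L^2$ on the incoming end of $\mc T$. By Step 2 and Gronwall's lemma, $\psi^n$ and $X\psi^n$ tend to $0$ in $L^2(\mc T)$. Moreover $Hw^n=-iXw^n-X\psi^n$, that is, $2\eta_+w^n=iX\psi^n$.

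Prolong $\mc T$ backwards into an extension of $S\Sigma_2$, and extend $w^n$ and $w$ by zero. The boundary terms created by differentiating the extended $w^n$ tend to $0$, because $\eps_n\to0$. Hence $Vw=0$ and $\eta_+w=0$ in distributions on the interior of the prolonged tube. So $w$ is locally an antiholomorphic function of the base point there. It vanishes on the added part, and therefore on all of $\mc T$. We conclude that $w=0$ almost everywhere on $\mc U_2$, hence almost everywhere outside $K_2$.

The complement of $K_2$ contains an arc of every fiber, for instance around the direction of a shortest path to the boundary. As $\overline w\in\mathscr H^2$ on the fibers, $w$ vanishes on almost every fiber. Since $F$ is continuous, its negative modes vanish on every fiber. Its Poisson integral is the required extension. Finally, the mode $-1$ of the distributional equation $XF=0$ reads $\eta_-F_0=0$, so $F_0$ is holomorphic.
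\end{proof}

\begin{lemma}\label{lemma:algebra}
For every $a\in\mc A$, the function $a^\sharp$ extends to a fiberwise holomorphic function on $Z:=D\Sigma_2\setminus\Gamma_2$. Its restriction to the zero section is holomorphic in the interior of $\Sigma_2$. The extension is multiplicative in $a$, and over the boundary it is the given element of $\mathscr N^+$.
\end{lemma}

\begin{proof}
Let $u_t$ be as in Proposition \ref{proposition:flat}, and choose $k$ such that $u_t^k$ and $u_t^{k+1}$ are flat. Lemma \ref{lemma:flat} gives fiberwise holomorphic functions $F=(u_t^k)^\sharp$ and $F'=(u_t^{k+1})^\sharp$ on $D\Sigma_2$. On the zero section they are holomorphic with boundary value $1$, so they equal $1$ there. In particular, they do not vanish identically on any fiber. We have $(F')^k=F^{k+1}$ on the circles, hence on the disks. So $F'/F$ has modulus $|F|^{1/k}$ and extends by zero across the zeros of $F$. This is a fiberwise holomorphic extension of $u_t^\sharp$ to $D\Sigma_2$.

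We claim that $u_t^\sharp\to1$ pointwise on $Z$ as $t\to0$. On $\mc U_2$ this follows directly from Proposition \ref{proposition:flat}. Now fix one flat power $u=u_{t_1}^k$. Since $|u|\leq Ce^{-L}$, we have
\[
|(u_t^\sharp-1)u^\sharp|\leq Ct
\]
on $S\Sigma_2$, and hence on $D\Sigma_2$. In a given fiber, $u_t^\sharp\to1$ uniformly on every concentric circle of radius less than $1$ which avoids the zeros of $u^\sharp$. The maximum principle proves the claim.

The open sets $\{u_t^\sharp\neq0\}$ thus cover $Z$. On each of them we define
\[
a^\sharp:=(au_t^k)^\sharp/(u_t^\sharp)^k,\qquad k\text{ large}.
\]
These definitions are compatible and multiplicative, because the relevant identities hold on the circles once the denominators are cleared. For the same reason, they give back $a$ over the boundary. On the zero section, $a^\sharp=(au_t^k)^\sharp$ is holomorphic by Lemma \ref{lemma:flat}.
\end{proof}

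\begin{proof}[Proof of Theorem \ref{theorem:transfer}]
Let $a:=he^U$ be given by Lemma \ref{lemma:extension}. It is invertible in $\mc A$, so $a^\sharp$ has no zero on $Z$. Its restriction $h^\sharp$ to the zero section is continuous, holomorphic in the interior, nowhere zero, and equal to $h$ on the boundary.

The set $Z$ retracts radially onto the zero section. Hence $a^\sharp=h^\sharp e^{U'}$ for a unique continuous function $U'$ on $Z$ which vanishes on the zero section. Over the boundary, $U'=U$. Let $\gamma_1,\gamma_2$ be corresponding chords, with initial vector $z$ and final vector $z'$. The function $he^U$ is constant along $\dot\gamma_1$, and $h^\sharp e^{U'}$ is constant along $\dot\gamma_2$. So the variations of $\log h$ along $\gamma_1$ and of $\log h^\sharp$ along $\gamma_2$ are both equal to $U(z)-U(z')$.
\end{proof}

\subsection{Recovery of the conformal class and of the marking}

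We keep the assumptions of Theorem \ref{theorem:transfer}. We need three classical properties of a non-compact Riemann surface $\mc S$, see \cite[Chapter 3]{Forster} and \cite[Chapter VII]{GR}:
\begin{itemize}
\item holomorphic functions separate points and provide local coordinates, and every continuous character of their algebra $\mc O(\mc S)$ is a point evaluation;
\item a compact set whose complement has no relatively compact component is holomorphically convex;
\item every class in $H^1(\mc S,\Z)$ is represented by $\dd h/(2\pi ih)$ for some nowhere zero $h\in\mc O(\mc S)$.
\end{itemize}
We apply them to the interior $\mc S$ of the extension \ref{G1} of $\Sigma_1$.

\begin{lemma}\label{lemma:conformal}
There is a conformal diffeomorphism $\Psi\colon\Sigma_2\to\Sigma_1$ equal to the identity on the boundary.
\end{lemma}

\begin{proof}
After adding a constant, Theorem \ref{theorem:transfer} applies to any $h\in\mc O(\mc S)$. So the boundary values of $h$ extend to a continuous function $h^\sharp$ on $\Sigma_2$, holomorphic in the interior. By the maximum principle, $h\mapsto h^\sharp$ is a homomorphism of algebras and $|h^\sharp|\leq\sup_{\Sigma_1}|h|$. For each $p\in\Sigma_2$ there is thus a unique point $\Psi(p)\in\mc S$ such that $h^\sharp(p)=h(\Psi(p))$ for all $h$. This point lies in $\Sigma_1$, by holomorphic convexity.

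The map $\Psi$ is continuous, holomorphic in the interior, and equal to the identity on the boundary. It is open on the interior, so it maps interior to interior. Its degree is one, as the orientations agree on the boundary. Hence it is a biholomorphism between the interiors. By Schwarz reflection in isothermal boundary charts, it is a diffeomorphism up to the boundary.
\end{proof}

We use $\Psi$ to identify the two surfaces. Thus $\Sigma_1=\Sigma_2=\Sigma$ and $g_2=e^{2\omega}g_1$, with $\omega=0$ on $\partial\Sigma$.

\begin{lemma}\label{lemma:marking}
Corresponding chords $\gamma_1$ and $\gamma_2$ are homotopic with fixed endpoints.
\end{lemma}

\begin{proof}
We now have $h^\sharp=h$ in Theorem \ref{theorem:transfer}. So every class of $H^1(\Sigma,\Z)$ vanishes on the loop $\gamma_1\gamma_2^{-1}$. This loop is therefore null-homologous, and lifts to closed loops in every connected double cover of $\Sigma$.

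Since this holds for all chords, the lifts of $g_1$ and $g_2$ to such a cover have the same scattering map. They are conformal and satisfy the assumptions of Theorem \ref{theorem:transfer}, so the argument applies to them again. By induction, $\gamma_1\gamma_2^{-1}$ lifts to closed loops in every finite tower of double covers.

Any regular cover whose deck group is a finite $2$-group is such a tower. Hence the loop belongs to every normal subgroup of $\pi_1(\Sigma)$ whose index is a power of $2$. The group $\pi_1(\Sigma)$ is free, and in a free group these subgroups have trivial intersection.
\end{proof}

\subsection{Proof of the main theorems}

The remaining steps are classical. Crofton's formula gives the lengths, as in \cite{CH}, and Croke's argument \cite{Croke} gives the conformal factor, as in \cite[Lemma 2.5]{GM}.

\begin{proof}[Proof of Theorem \ref{theorem:scattering}]
Assume first that the surfaces carry orientations which agree along the boundary. By Lemmas \ref{lemma:conformal} and \ref{lemma:marking}, we may suppose that $g_2=e^{2\omega}g_1$ on $\Sigma$, and that the two scattering maps agree on $\wt\Sigma$.

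Both $\Gamma_1$ and $\Gamma_2$ meet every fiber in a null set. For $\Gamma_1$ this is Lemma \ref{lemma:modes}(i). For $\Gamma_2$ it holds because, for large $k$, the fiberwise holomorphic function $(u_t^k)^\sharp$ vanishes on $\Gamma_2$ and equals $1$ on the zero section.

Let $\gamma_i$ be the $g_i$-chord of $\wt\Sigma$ joining two boundary points $x$ and $y$. By Crofton's formula, the oriented $g_i$-geodesics crossing $\gamma_i$ have Liouville measure equal to four times the $g_i$-length of $\gamma_i$. Almost all of them are chords. A chord with endpoints $x',y'\notin\{x,y\}$ meets $\gamma_i$ at most once, and transversally. So it meets $\gamma_i$ exactly when their intersection number modulo $2$ is non-zero, and this number depends only on $x,y,x',y'$. The initial vectors of these chords therefore form the same set for $i=1,2$, up to a null set, and the Liouville measures agree on the boundary. Hence $\ell_{g_1}=\ell_{g_2}$.

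Santal\'o's formula now gives $\vol_{g_1}(\Sigma)=\vol_{g_2}(\Sigma)$. Since $\gamma_2$ is minimizing, $\int_{\gamma_1}e^\omega$ is at least the common length of $\gamma_1$ and $\gamma_2$. Integrating over the chords of $\Sigma$ gives $\int_\Sigma e^\omega\,\dd\vol_{g_1}\geq\vol_{g_1}(\Sigma)$. Consequently
\[
\int_\Sigma(e^\omega-1)^2\,\dd\vol_{g_1}=2\vol_{g_1}(\Sigma)-2\int_\Sigma e^\omega\,\dd\vol_{g_1}\leq0,
\]
and $\omega=0$.

In general, let $\widehat\Sigma_i$ be the orientation cover of $\Sigma_i$, which may be disconnected. The boundaries of these covers are naturally identified, and their canonical orientations agree there. By Lemma \ref{lemma:jacobi}(i), corresponding chords have the same parallel transport, so the covers have the same scattering map. Two distinct boundary points lie in the same component exactly when a chord joins them, so the components match. The first case gives an isometry $\widehat\Sigma_1\to\widehat\Sigma_2$ equal to the identity on the boundary. Such an isometry is unique. It therefore intertwines the deck involutions, and descends to the required map $\phi$.
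\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:lens}]
By Proposition \ref{proposition:lens}, the hypotheses of Theorem \ref{theorem:scattering} are satisfied.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:marked}]
The two metrics induce the same distance $d$ on $\partial\wt\Sigma$, and hence the same metric on $\partial\Sigma$. As the boundary is strictly convex for $g_1$, the triangle inequality for $d$ is strict on triples of distinct points. So a $g_2$-shortest path $\gamma_2$ between distinct points $x,y\in\partial\wt\Sigma$ meets the boundary only at its endpoints, and is a geodesic.

Move $\gamma_2$ by the flows of vector fields tangent to the boundary. The first variation formula shows that the tangential parts of its initial and final velocities are dual to $-\partial_xd$ and $\partial_yd$. The same holds for the $g_1$-chord $\gamma_1$ from $x$ to $y$. Thus the lens data agree on the domain of $S_{g_1}$.

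As at the start of \S\ref{section:lens}, the boundary is then strictly convex for $g_2$. So the domain of $S_{g_2}$ is open, and $\ell_{g_2}$ is continuous on it. The domain of $S_{g_1}$ is dense, and $\ell_{g_1}\to\infty$ at each trapped direction. Hence the two domains coincide.

Theorem \ref{theorem:lens} gives an isometry $\phi$ fixing the boundary. It sends the projection of each $\gamma_1$ to that of $\gamma_2$, so it preserves every homotopy class of arcs with fixed endpoints on $\partial\Sigma$. By the Alexander method \cite[\S2.3]{FM}, a diffeomorphism with this property is isotopic to the identity relative to the boundary.
\end{proof}

\begin{thebibliography}{BMP24}

\bibitem[AL25]{AL} S. Alexakis and M. Lassas, \emph{Lens rigidity in 2D: the reconstruction of a Riemann surface from its geodesic lengths}, arXiv:2510.27085.

\bibitem[BLP23]{BLP} J. Bohr, T. Lefeuvre and G. P. Paternain, \emph{Invariant distributions and the transport twistor space of closed surfaces}, arXiv:2301.07391.

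\bibitem[BMP24]{BMP} J. Bohr, F. Monard and G. P. Paternain, \emph{Biholomorphism rigidity for transport twistor spaces}, arXiv:2410.06359.

\bibitem[BP21]{BP} J. Bohr and G. P. Paternain, \emph{The transport Oka--Grauert principle for simple surfaces}, arXiv:2108.05125.

\bibitem[Car52]{Carleson} L. Carleson, \emph{Sets of uniqueness for functions regular in the unit circle}, Acta Math. 87 (1952), 325--345.

\bibitem[CGL24]{CGL} M. Ceki\'c, C. Guillarmou and T. Lefeuvre, \emph{Local lens rigidity for manifolds of Anosov type}, Anal. PDE 17 (2024), 2737--2795.

\bibitem[Cro91]{Croke} C. B. Croke, \emph{Rigidity and the distance between boundary points}, J. Differential Geom. 33 (1991), 445--464.

\bibitem[CH16]{CH} C. B. Croke and P. Herreros, \emph{Lens rigidity with trapped geodesics in two dimensions}, Asian J. Math. 20 (2016); arXiv:1108.4938.

\bibitem[Dur70]{Duren} P. L. Duren, \emph{Theory of $H^p$ spaces}, Academic Press, 1970.

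\bibitem[EL23]{EL} A. Erchenko and T. Lefeuvre, \emph{Marked boundary rigidity for surfaces of Anosov type}, arXiv:2305.06893.

\bibitem[FM12]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[For81]{Forster} O. Forster, \emph{Lectures on Riemann surfaces}, Springer, 1981.

\bibitem[GGJ22]{GGJ} Y. Guedes Bonthonneau, C. Guillarmou and M. J\'ez\'equel, \emph{Scattering rigidity for analytic metrics}, arXiv:2201.02100.

\bibitem[Gui17]{Gui} C. Guillarmou, \emph{Lens rigidity for manifolds with hyperbolic trapped sets}, J. Amer. Math. Soc. 30 (2017), 561--599. Numbering as in arXiv:1412.1760.

\bibitem[GLP25]{GLP} C. Guillarmou, T. Lefeuvre and G. P. Paternain, \emph{Marked length spectrum rigidity for Anosov surfaces}, Duke Math. J. 174 (2025).

\bibitem[GM18]{GM} C. Guillarmou and M. Mazzucchelli, \emph{Marked boundary rigidity for surfaces}, Ergodic Theory Dynam. Systems 38 (2018); arXiv:1602.02946.

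\bibitem[GMT17]{GMT} C. Guillarmou, M. Mazzucchelli and L. Tzou, \emph{Boundary and lens rigidity for non-convex manifolds}, arXiv:1711.10059.

\bibitem[GR65]{GR} R. C. Gunning and H. Rossi, \emph{Analytic functions of several complex variables}, Prentice-Hall, 1965.

\bibitem[Har60]{Hartman} P. Hartman, \emph{On local homeomorphisms of Euclidean spaces}, Bol. Soc. Mat. Mexicana 5 (1960), 220--241.

\bibitem[Mil63]{Milnor} J. Milnor, \emph{Morse theory}, Princeton University Press, 1963.

\bibitem[Mor24]{Morse} H. M. Morse, \emph{A fundamental class of geodesics on any closed surface of genus greater than one}, Trans. Amer. Math. Soc. 26 (1924), 25--60.

\bibitem[PSU23]{PSU} G. P. Paternain, M. Salo and G. Uhlmann, \emph{Geometric inverse problems, with emphasis on two dimensions}, Cambridge University Press, 2023.

\bibitem[PU05]{PU} L. Pestov and G. Uhlmann, \emph{Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. 161 (2005), 1093--1110.

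\bibitem[SU11]{SU} M. Salo and G. Uhlmann, \emph{The attenuated ray transform on simple surfaces}, J. Differential Geom. 88 (2011), 161--187.

\bibitem[Wen15]{Wen} H. Wen, \emph{Simple Riemannian surfaces are scattering rigid}, Geom. Topol. 19 (2015), 2329--2357.

\bibitem[Whi43]{Whitney} H. Whitney, \emph{Differentiable even functions}, Duke Math. J. 10 (1943), 159--160.

\end{thebibliography}

\end{document}
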